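\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1:}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Intermittency at the Kolmogorov scale for weak solutions\\
of the $3D$ Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gibbon and Doering divided the time-axis of a forced, periodic Navier-Stokes
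flow into good and bad intervals. Their division depends on the number of
derivatives considered, and it rests on length scales that approach
$\Rey^{-3}$. In this paper the division is made in space-time, for all
derivatives at once, at the Kolmogorov scale $\Rey^{-3/4}$. For every suitable
weak solution, the mean fourth power of a pointwise inverse radius of
analyticity is shown to be bounded above and below by absolute multiples of
the mean dissipation rate. Landau's count of $\Rey^{9/4}$ cells follows as an
upper bound, as does the endpoint estimate $\nabla^n u\in L^{4/(n+1)}$ for
every $n$. The cases $\nabla^2u\in L^{4/3}$ and $\nabla^3u\in L^1$ are proved
for all weak solutions in the energy class, with no energy inequality. Finally,
the original bad intervals are shown to be shorter than previously estimated,
over a wider range of parameters that includes the missing case $n=1$.
\end{abstract}

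\section{Introduction}\label{intro}

Since the measurements of Batchelor and Townsend \cite{BT} it has been known
that the fine structure of a turbulent flow is concentrated in brief events
occupying small regions. Away from these events, a grid at the Kolmogorov
length is expected to resolve the motion. The question considered here is
whether this expectation can be deduced from the equations
\begin{equation}\label{NS}
u_t+u\cdot\nabla u=\nu\Delta u-\nabla p+f(x),\qquad \dv u=0 .
\end{equation}

The setting is that of the main results of Gibbon and Doering \cite{GD}. The
domain is the periodic cube $V=[0,L]^3$, the velocity has mean zero, and $f$ is
divergence-free with Fourier modes on the shell $|k|=\ell^{-1}=2\pi/L$. Units
are chosen so that $\nu=\ell=1$. Table \ref{tab1} lists the parameters, and
$\Gr\ge1$ is assumed throughout. The average $\av{\Phi}$ is a generalized limit
of $T^{-1}\int_1^T\Phi\,dt$ as $T\to\infty$. Constants $c$ are absolute unless
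a dependence is indicated.

\begin{table}[ht]
\centering
\caption{Parameters and variables in the units $\nu=\ell=1$. The number
$\delta\in[0,\frac16)$ is fixed; in \cite{GD} it is taken to be negligibly
small.}\label{tab1}
\smallskip
\begin{tabular}{ll}
\hline
Squared semi-norms & $H_n=\int_V|\nabla^nu|^2dx$\\
Grashof and Reynolds numbers & $\Gr^2=|V|^{-1}\|f\|_2^2$,\quad
$\Rey^2=|V|^{-1}\av{H_0}$\\
Kolmogorov length & $\eta_K^{-4}=|V|^{-1}\av{H_1}$\\
Moments of the spectrum & $F_n=H_n+|V|\Gr^{1-2\delta}$,\quad
$\kappa_n=(F_n/F_0)^{1/2n}$\\
Exponents & $\lambda_n=3-\frac5{2n}+\frac\delta n$\\
\hline
\end{tabular}
\end{table}

Three classes of solution will appear. A \emph{weak solution} is a weakly
continuous distributional solution in $L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$ for
every $T$. Its pressure is $p=R_iR_j(u_iu_j)$, where the $R_i$ are Riesz
transforms. It is a \emph{Leray solution} if
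\begin{equation}\label{EI}
\tfrac12\dot H_0\le-H_1+\int_Vf\cdot u\,dx
\end{equation}
in the sense of distributions, and it is \emph{suitable} if, in the same sense,
\begin{equation}\label{LEI}
(\partial_t-\Delta)\tfrac12|u|^2+\dv\left[(\tfrac12|u|^2+p)u\right]
+|\nabla u|^2\le f\cdot u .
\end{equation}
Suitable solutions are Leray solutions. They exist globally for all $L^2$ data,
and those produced by Leray's mollification are suitable \cite{Leray,CKN}.

Starting from the bound $\av{\kappa_n}\le c_n\Rey^{\lambda_n}$ of \cite{DG},
which builds on Foias, Guillop\'e and Temam \cite{FGT}, Gibbon and Doering
fixed $0<\mu<1$ and called an interval \emph{bad} if on it
\begin{equation}\label{GDbad}
c_n\frac{\kappa_{n+1}}{\kappa_n}<(L\kappa_n)^\mu\Rey^{-\lambda_n},
\qquad\text{which forces}\qquad\kappa_n>c_{n,\mu}\Rey^{\lambda_n/\mu}.
\end{equation}
They showed that bad intervals fill at most a fraction of order
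$\Rey^{-\lambda_n(1/\mu-1)}$ of the time-axis, and they bounded their widths
for $n\ge2$ and a restricted range of $\mu$. The intervals may change with $n$,
they carry no spatial information, and the scales involved lie far below
$\eta_K$ when $n\ge2$.

Later work in this direction has not reached the Kolmogorov scale for higher
derivatives. Gibbon obtained a space-time division for $\nabla\curl u$ under
the assumption of regularity \cite{G09}, and a two-parameter family of inverse
lengths for weak solutions \cite{G19}. The exponents of $\Rey$ in that family
exceed $3/4$ beyond the first derivative and tend to $3$. Estimates of the
radius of analyticity that are uniform over the box \cite{FT,DT,BJMT} are
governed by the worst point of the flow.

The closest results come from the study of higher derivatives of unforced
flows. Constantin \cite{Con} obtained $\nabla^2u\in L^q$ in space-time for
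$q<4/3$, and Lions \cite{Lions} obtained $L^{4/3,\infty}$. Vasseur \cite{Vas}
introduced a rescaling along mollified trajectories. With it Choi and Vasseur
\cite{CV} proved weak-$L^{4/(n+1)}$ bounds and the local integrability of
derivatives of any order below three. Vasseur and Yang \cite{VY} reached the
Lorentz spaces $L^{4/3,q}$, $q>4/3$, for suitable solutions, and noted that the
endpoint escaped their method. Yang \cite{Yang} constructed a scale function
that controls all derivatives, with unspecified constants $C_n$, and whose
inverse lies in the weak spaces $L^{4,\infty}_{t,x}$ and
$L^\infty_tL^{2,\infty}_x$. In the periodic setting, the estimates below
replace these weak spaces by the strong ones and give analytic dependence
on $n$.

\section{Summary of results}\label{summary}

\subsection{The long-time average of a local wave-number}

At almost every time a Leray solution is analytic in $x$. At such times define
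\begin{equation}\label{kappa}
\kappa(x,t)=\sup_{|\alpha|\ge1}
\left(\frac{|\partial^\alpha u(x,t)|}{|\alpha|!}\right)^{1/(|\alpha|+1)} .
\end{equation}
Thus $\kappa$ is the least number for which every derivative of every order
$n\geq1$ at $(x,t)$ is at most $n!\,\kappa^{n+1}$. The main result, Theorem
\ref{main} in \S\ref{inter}, is that for suitable solutions
\begin{equation}\label{twosided}
\tfrac13\,\eta_K^{-4}\le\av{\fint_V\kappa^4dx}\le c\,\eta_K^{-4}
\le c\,\Rey^3 .
\end{equation}
In terms of $\eta_K$, only the constants can be improved.

The new ingredient is the Riccati equation $\dot y=\gamma-y^2$ along each
particle path, where $\gamma$ is an integrable majorant of the local
dissipation and of the pressure Hessian. It turns out that $\kappa^2\le c\,y$.
The integral of $y^2$ is then found by integrating the equation. This avoids
the space-time maximal functions and coverings which lead to weak-type bounds.

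\subsection{Good and bad regions of space-time}

For any $0<\mu<1$, call $(x,t)$ \emph{good} if $\kappa(x,t)\le\Rey^{3/(4\mu)}$
and \emph{bad} otherwise. The bad points fill a fraction at most
$c\,\Rey^{-3(1/\mu-1)}$ of space-time. Moreover, the whole flow, bad regions
included, is resolved by an adapted mesh having on average at most
$c\,\Rey^{9/4}$ cells. These statements, and the strong form of all the
mixed-norm bounds on $\nabla^nu$ in the periodic case of \cite{Yang}, make up
Corollary \ref{cor}. Theorem \ref{weak} in \S\ref{nolei} removes the hypothesis
of suitability for second and third derivatives.

\subsection{The bad intervals of the time-axis}

Theorem \ref{width} and Corollary \ref{widthcor} in \S\ref{bad} concern the
intervals (\ref{GDbad}) themselves, for every Leray solution. For $n\geq2$ the
exponent $a_n$ that governs their widths in \cite{GD} is replaced by $a_n^*$,
where
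\begin{equation}\label{an}
a_n=\frac{(2n-2)\lambda_{n+1}/\mu-(10n-1)}{2n-1},\qquad
a_n^*=\frac{2n\lambda_n/\mu-(8n-8)}{2n-1}>a_n+1 .
\end{equation}
Table \ref{tab2} compares the results.

\begin{table}[ht]
\centering
\caption{Comparison with \cite{GD}, with constants omitted and $\delta=0$. The
upper rows compare the two divisions. The lower rows refer to the same
intervals (\ref{GDbad}).}\label{tab2}
\smallskip
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\hline
 & Gibbon and Doering & This paper\\
\hline
Set divided & time, for each $n$ & space-time, all $n$ together\\
Threshold & $\kappa_n>\Rey^{\lambda_n/\mu}$ & $\kappa>\Rey^{3/(4\mu)}$\\
Bad fraction & $\Rey^{-\lambda_n(1/\mu-1)}$ & $\Rey^{-3(1/\mu-1)}$\\
\hline
Width, $n=1$ & no estimate & $\Rey^{-1/\mu}\ln\Rey$, all $\mu<1$\\
Width, $n\ge2$ & $\Rey^{-a_n}$, or $\Rey^{-1}\ln\Rey$ if $a_n<1$ &
$\Rey^{-a_n^*}$\\
Range, $n=2$ & $\mu<13/57$ & $\mu<7/8$\\
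Range, $n\to\infty$ & $\mu<3/5$ & $\mu\le3/4$\\
\hline
\end{tabular}
\end{table}

\section{Standard estimates}\label{standard}

\subsection{Energy and regular times}\label{energy}

The force satisfies $\|\partial^\alpha f\|_\infty\le c\,\Gr$ for all $\alpha$.
For Leray solutions the bounds of Doering and Foias \cite{DF} and Poincar\'e's
inequality give
\begin{equation}\label{DF}
\Gr\le c\,\Rey^2\le c\av{H_1}\le c\,\Rey^3 .
\end{equation}
By (\ref{EI}), $F_0\le c\,\Gr^2\le c\,\Rey^4$ after an initial transient.

Two classical facts about Leray solutions are needed \cite{Leray,FT,DT}. First,
there is an open set of \emph{regular times}, of full measure, on which $u$ is
smooth in $(x,t)$ and analytic in $x$. Second, there is a small $c_0>0$ with
the following property. If $s$ is regular and $h\ge\max(H_1(s),\Gr)$, then all
times in $[s,s']$, $s'=s+c_0h^{-2}$, are regular, and
\begin{equation}\label{local}
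H_1\le2h\ \text{ on }[s,s'],\qquad H_n(s')\le c_nh^{2n-1}.
\end{equation}

\subsection{Maximal functions}

Functions on $V$ are extended periodically to $\mathbb R^3$, and $M$ is the
Hardy-Littlewood maximal operator in $x$. Let $\cF$ be the set of Schwartz
functions with
$\sum_{|\alpha|\le11}\int(1+|z|)^{10}|\partial^\alpha\phi|\,dz\le1$. With
$\phi_r=r^{-3}\phi(\cdot/r)$, the grand maximal function is
\[
g^*(x)=\sup_{\phi\in\cF,\ r>0}|\phi_r*g(x)|\le c\,Mg(x).
\]
Translation by $z$ maps $\cF$ into $(1+|z|)^{10}\cF$. Define
\[
m=\big(M|\nabla u|^{12/7}\big)^{7/12},\qquad P=(\nabla^2p)^* .
\]
The Sobolev-Poincar\'e inequality, summed over dyadic balls, shows that at
every Lebesgue point $x$ of $u(\cdot,t)$
\begin{equation}\label{poinc}
\Big(\fint_{B(x,R)}|u-u(x)|^4\Big)^{1/4}\le c\,R\,m(x)\qquad(R>0).
\end{equation}

\begin{lemma}\label{hardy}
$\int_V(m^2+P)\,dx\le c\,H_1$.
\end{lemma}

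\begin{proof}
The bound on $m$ is the maximal theorem in $L^{7/6}$. On $\mathbb R^3$ the
bound $\|P\|_1\le c\|\nabla u\|_2^2$ is known: $-\Delta p=
\partial_iu_j\partial_ju_i$ has Hardy norm at most $c\|\nabla u\|_2^2$
\cite{CLMS}, while the Hardy space $\mathcal H^1$ is preserved by Riesz
transforms and characterized by $g^*\in L^1$ \cite{FS}.

To transfer this to $V$, first let $u=\curl A$ be smooth and periodic. Take a
cut-off $\chi$ equal to $1$ on $B(0,2)$, put $\chi_N=\chi(\cdot/N)$, and let
$p^N$ be the whole-space pressure of $\curl(\chi_NA)$. Then
$\Delta(p^N-\chi_N^2p)$ is $O(N^{-1})$ on a set of volume $O(N^3)$ and zero
elsewhere. Hence $\|\nabla^2p^N-\chi_N^2\nabla^2p\|_2=O(N^{1/2})$. If $P_R$ is
the supremum defining $P$ restricted to $r\le R$, it follows that
$\int_{B(0,N)}P_R\le cN^3H_1+O(N^2)$. Divide by $N^3$, then let $N\to\infty$
and $R\to\infty$. Mollification and Fatou's lemma give the case $u\in H^1$.
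\end{proof}

\subsection{Particle paths}

A weak solution is divergence-free and belongs to $L^1(0,T;W^{1,1})$. By
DiPerna and Lions \cite{DL} it therefore has a flow $X(t,a)$ such that each
$X(t,\cdot)$ preserves Lebesgue measure on $V$ and, for almost every $a$, the
path is absolutely continuous with $\dot X=u(X,t)$. Put
\begin{equation}\label{gamma}
\gamma(t,a)=(m^2+P)(X(t,a),t)+\Gr,\qquad\text{so that}\quad
\int_V\gamma\,da\le c\,(H_1+\Gr).
\end{equation}
By Fubini's theorem, for almost every $a$ the function $\gamma(\cdot,a)$ is
integrable on bounded intervals, and $X(t,a)$ is a Lebesgue point of
$u(\cdot,t)$ for almost every $t$. Only such paths are used, and the label $a$
is usually omitted.

\section{Intermittency: the binary form of space-time}\label{inter}

For $0\le t_0<t_1<t_2$ write
\[
\cR=\frac1{t_1-t_0}+\int_{t_0}^{t_2}(H_1+\Gr)\,dt .
\]

\begin{theorem}\label{main}
Every suitable weak solution satisfies
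\begin{equation}\label{mainineq}
\esssup_{t_1<t<t_2}\int_V\kappa^2dx+\int_{t_1}^{t_2}\!\!\int_V\kappa^4dx\,dt
\le c\,\cR .
\end{equation}
Consequently the two-sided estimate (\ref{twosided}) holds.
\end{theorem}

\begin{remark}
Neither power of $\kappa$ in (\ref{mainineq}) can be raised. Take
$f=\sqrt2\sin x_2\,e_1$ and $u=f+Ne^{-N^2t}\sin(Nx_2)e_1$, with $t_j=jN^{-2}$
and $N$ large. Then $\cR\le cN^2$, while $\kappa\ge N/c$ on a fixed fraction of
$V$ for $t_1<t<t_2$.
\end{remark}

\begin{remark}
The proofs of (\ref{mainineq}) and of Theorem \ref{weak} also apply to $f=0$,
with $\Gr$ replaced by $1$.
\end{remark}

By a translation in time it may be assumed, here and in \S\ref{nolei}, that
$t_0=0$.

\subsection{A Riccati equation along the paths}

On each path solve $\ddot w=\gamma w$ with $w(0)=0$, $\dot w(0)=1$, and set
$y=\dot w/w$. Then $y$ is positive and finite for $t>0$, and
\begin{equation}\label{ric}
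\dot y=\gamma-y^2,\qquad y(0+)=\infty .
\end{equation}
Let $\vartheta(t)=\min(1,t/t_1)^2$ and $J(t)=[\,t-1/(2y(t)),\,t\,]$.

\begin{lemma}\label{riclem}
For every $t>0$, $y(t)\ge\max(1,1/t)$, so that $J(t)\subset[t/2,t]$. Moreover
\begin{equation}\label{window}
y\le2y(t)\ \text{ on }J(t),\qquad\int_{J(t)}\gamma\,ds\le3y(t),
\end{equation}
\begin{equation}\label{ricint}
\sup_{0<t\le t_2}\vartheta\int_Vy\,da+\int_0^{t_2}\!\!\int_V\vartheta y^2da\,dt
\le c\,\cR .
\end{equation}
\end{lemma}

\begin{remark}
Windows whose length is reciprocal to the mass they contain are familiar from
one-dimensional Lieb-Thirring inequalities; see Weidl \cite{Weidl}.
\end{remark}

\begin{proof}
Since $\gamma\ge1$, we have $(1/y)\dot{}\le1-(1/y)^2$, and so
$1/y\le\tanh t$. The same inequality gives $1/y(s)\ge1/y(t)-(t-s)$ for $s<t$,
which is the first part of (\ref{window}). Integration of (\ref{ric}) then
gives $\int_{J(t)}\gamma\le y(t)+4y(t)^2|J(t)|=3y(t)$.

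The function $w$ is increasing and $w\ge t$, so $\dot w=1+\int_0^t\gamma w$
implies $y\le1/t+\int_0^t\gamma$. Hence $\vartheta y\to0$ as $t\to0$, and for
$t\le t_2$
\[
\vartheta(t)y(t)+\int_0^t\vartheta y^2ds
=\int_0^t(\vartheta\gamma+\dot\vartheta y)\,ds
\le\frac2{t_1}+2\int_0^{t_2}\gamma\,ds .
\]
Now integrate in $a$ and use (\ref{gamma}).
\end{proof}

\subsection{Two local estimates}

Write $B_\rho=B(0,\rho)$ and $Q_\rho=B_\rho\times(-\rho^2,0)$, with points
$z=(\xi,s)$, and let $Q_\rho(z)=z+Q_\rho$. The first lemma is a forced version
of the one-scale criteria in \cite{GP,HWZ}. Its first step follows Guevara and
Phuc \cite{GP}, and its second is the induction of Caffarelli, Kohn and
Nirenberg \cite{CKN}. The proof is included because the force is only
integrable in time.

\begin{lemma}\label{bounded}
Let $v$ be a divergence-free field in the energy class on $B_4\times(-4,0)$,
and let $\pi=R_iR_j(\one_{B_4}v_iv_j)$ on $\mathbb R^3$. Suppose that
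(\ref{LEI}) holds in $Q_2$ with $(v,\pi,b)$ in place of $(u,p,f)$, and that
\[
\|v\|_{L^2(-4,0;L^4(B_4))}+\|b\|_{L^1(-4,0;L^\infty(B_2))}\le\eps .
\]
If $\eps$ is below an absolute constant, then $|v|\le c\,\eps$ a.e.\ in
$Q_{1/2}$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Test (\ref{LEI}) with $\zeta^2$, where $\zeta=1$ on $Q_{3/2}$
and $\zeta$ vanishes near the parabolic boundary of $Q_2$. The quantity
$S=\esssup_s\int|v|^2\zeta^2+\iint|\nabla v|^2\zeta^2$ satisfies
\[
S\le c\,\eps^2+c\,S^{1/2}\left(\|v\|^2_{L^2L^4}+\|\pi\|_{L^1L^2}
+\|b\|_{L^1L^\infty}\right).
\]
Since $\|\pi\|_{L^1L^2}\le c\,\eps^2$, this gives $S\le c\,\eps^2$.

\step2 Fix $z_0=(\xi_0,s_0)\in Q_{1/2}$. Put $r_j=2^{-j}$, $B^j=B(\xi_0,r_j)$,
$Q^j=Q_{r_j}(z_0)$ and
\[
e_j=r_j^{-3}\Big(\esssup_{s_0-r_j^2<s<s_0}\int_{B^j}|v|^2
+\iint_{Q^j}|\nabla v|^2\Big).
\]
By Step 1, $e_0,e_1,e_2\le c\,\eps^2$. Let $k\ge3$ and $e=\max_{j<k}e_j$. Then
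$e_k\le8e$, and interpolation gives
\begin{equation}\label{cubic}
\iint_{Q^j}|v|^3\le c\,r_j^5e^{3/2}\qquad(0\le j\le k).
\end{equation}
For $s\le s_0$ choose cut-offs $0\le\zeta_j\le1$, equal to $1$ on $Q^{j+1}$ and
supported in $Q^j$, with $|\nabla\zeta_j|\le c/r_j$. Let $\Gamma$ be the heat
kernel evaluated at $(\xi-\xi_0,\,s_0+r_k^2-s)$, and let $\psi=\zeta_1\Gamma$.
Then
\[
|\psi_s+\Delta\psi|\le c,\qquad\int\psi\,d\xi\le1,\qquad
\psi\ge c^{-1}r_k^{-3}\ \text{ on }Q^k .
\]
Also $\psi=\sum_{j=1}^k\psi_j$, where $\psi_j=(\zeta_j-\zeta_{j+1})\Gamma$ for
$j<k$ and $\psi_k=\zeta_k\Gamma$. Each $\psi_j$ is supported in $Q^j$ and has
$|\nabla\psi_j|\le c\,r_j^{-4}$.

Test (\ref{LEI}) with $\psi$. The part of $\pi$ generated by $B_4\setminus B^0$
has gradient at most $c\|v\|_{L^4(B_4)}^2$ on $B^1$, and is included in $b$.
When it is paired with $v\cdot\nabla\psi_j$, the rest is split as
$\pi_j+\pi_j'$, these being generated by $B^{j-1}$ and $B^0\setminus B^{j-1}$
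respectively. The Calder\'on-Zygmund inequality and the size of the kernel give
\[
\|\pi_j\|_{L^{3/2}(Q^j)}\le c\|v\|^2_{L^3(Q^{j-1})},\qquad
\sup_{B^j}|\nabla\pi_j'|\le c\sum_{i=0}^{j-2}r_i^{-4}\int_{B^i}|v|^2
\le c\,r_j^{-1}e .
\]
Because $\dv v=0$, the value $\pi_j'(\xi_0,s)$ may be subtracted from
$\pi_j'$, leaving a function bounded by $c\,e$ on $Q^j$. By (\ref{cubic}), the
cubic and pressure terms belonging to $\psi_j$ total at most $c\,r_je^{3/2}$.
Thus $S'=\esssup_s\int|v|^2\psi+\iint|\nabla v|^2\psi$ satisfies
$S'\le c(\eps^2+e^{3/2}+\eps S'^{1/2})$, and hence
\[
e_k\le c\,S'\le c_1(\eps^2+e^{3/2})
\]
with $c_1$ absolute. Enlarge $c_1$ to cover $k\le2$. For small $\eps$,
induction gives $e_k\le2c_1\eps^2$ for all $k$, and Lebesgue's differentiation
theorem completes the proof.
\end{proof}

The second lemma is a quantitative form of interior analyticity, a subject
treated in \cite{Kahane,BGK}.

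\begin{lemma}\label{analytic}
There are absolute constants $\theta>0$ and $A\ge1$ with the following
property. Let $v$ be a divergence-free field in the energy class on $Q_{1/2}$
with $\curl(v_s-\Delta v+v\cdot\nabla v-g)=0$. If $|v|\le\theta$, and
$|\partial^\alpha g|\le\theta$ for all spatial derivatives of order
$|\alpha|\ge0$, then $|\partial^\alpha v|\le(8A)^{|\alpha|}|\alpha|!$ a.e.\ in
$Q_{1/8}$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} If $\dv w=0$ and $\curl(w_s-\Delta w-G)=0$ in $Q_\rho$, then
\begin{equation}\label{stokes}
\|\nabla w\|_{L^\infty(Q_{\rho/2})}\le
c\left(\rho^{-1}\|w\|_{L^\infty(Q_\rho)}+\rho\|G\|_{L^\infty(Q_\rho)}\right).
\end{equation}
To see this, scale to $\rho=1$. The heat potential $W$ of $G\one_{Q_1}$ is
bounded in $L^\infty_sC^{1,1/2}_\xi$ by $c\|G\|_\infty$. The field
$\curl(w-W)$ solves the heat equation and is a derivative of a bounded field,
so all its derivatives are bounded on $Q_{3/4}$. Hence $\curl w$ is bounded in
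$L^\infty_sC^{1/2}_\xi(Q_{3/4})$ by $c(\|w\|_\infty+\|G\|_\infty)$. Schauder's
estimate for $-\Delta w=\curl\curl w$ gives (\ref{stokes}).

\step2 By Serrin's interior regularity argument \cite{Serrin}, which uses only
the vorticity equation, each spatial derivative of the bounded solution $v$ is
bounded on $Q_{1/4}$. Therefore, with $d(z)=\frac14-\max(|\xi|,|s|^{1/2})$,
the numbers
\[
N_n=\max_{|\alpha|=n}\|d^n\partial^\alpha v\|_{L^\infty(Q_{1/4})}
\]
are finite. For $|\alpha|=n$ apply (\ref{stokes}) on $Q_\rho(z)$, with
\[
\rho=\frac{d(z)}{n+2},\qquad w=\partial^\alpha v,\qquad
G=\partial^\alpha(g-v\cdot\nabla v).
\]
On this cylinder $|d-d(z)|\le\rho$, so $d^j$ and $d(z)^j$ agree to within a
factor $3$ for $j\le n+1$. Leibniz's rule gives
\[
N_{n+1}\le c\,(n+2)N_n+\frac c{n+2}
\Big(\theta+\sum_{j=0}^n\binom njN_jN_{n+1-j}\Big).
\]
In terms of $\sigma_n=N_n/n!$, and with an absolute $c_2\ge1$,
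\[
\sigma_{n+1}\le c_2\Big(\sigma_n+\theta
+\frac1{n+2}\sum_{j=0}^n\sigma_j\sigma_{n+1-j}\Big).
\]
Choose $A=4c_2$ and $\theta=1/A$. Suppose that $\sigma_j\le\theta A^j$ for
$j\le n$, as is true for $n=0$. The term $j=0$ is at most
$\frac14\sigma_{n+1}$, and so
\[
\tfrac34\sigma_{n+1}\le2c_2\theta A^n+\tfrac14\theta A^{n+1}
=\tfrac34\theta A^{n+1}.
\]
This closes the induction. Finally, $d\ge1/8$ on $Q_{1/8}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It will be shown that on almost every path, at every regular time $t>0$,
\begin{equation}\label{key}
\kappa(X(t),t)^2\le c\,y(t).
\end{equation}
The mollified frame and the use of $P$ come from \cite{Vas,CV}. The comparison
of two paths by a maximal function is in the spirit of Crippa and De Lellis
\cite{CDL}.

\step1 Let $\eps$ be a small absolute constant and put $r^2=\eps^2/(3y(t))$.
Then $r\le1$ and $[t-4r^2,t]\subset J(t)$, so (\ref{window}) gives
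$r^2\int_{t-4r^2}^t\gamma\le\eps^2$. In particular $r^4\Gr\le\eps^2$. Replace
$u$ by $r\,u(r\,\cdot,\,t+r^2\cdot)$ and rescale $p$, $f$ and $X$ accordingly.
The functions $m^2$ and $P$ are both multiplied by $r^4$. Writing $m(s)$ and
$P(s)$ for their values on the path, we have in the new variables
\begin{equation}\label{small}
\int_{-4}^0(m^2+P)\,ds\le\eps^2,\qquad
|\partial^\alpha f|\le c\,\eps^2\quad(|\alpha|\ge1).
\end{equation}

\step2 Fix a radial $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$ and
$\int\phi=1$. Solve
\[
\dot Z=(\phi*u)(Z,s),\qquad Z(0)=X(0).
\]
As long as $|Z-X|\le1$, (\ref{poinc}) gives $|\dot Z-\dot X|\le c\,m(s)$. Since
$\int_{-4}^0m\,ds\le2\eps$, continuity shows that $|Z-X|\le1$ on all of
$[-4,0]$. Define
\[
v(\xi,s)=u(Z(s)+\xi,s)-\dot Z(s),
\]
and let $\bar p$ and $\bar f$ be the corresponding translates of $p$ and $f$.
By (\ref{NS}), $\phi*u$ is Lipschitz in space and time, so $\dot Z$ is
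Lipschitz. By Galilean invariance, $v$ satisfies (\ref{NS}) and (\ref{LEI})
with pressure $\bar p$ and force $\bar f-\ddot Z$. From the definition of $Z$
and (\ref{poinc}),
\begin{equation}\label{vsmall}
\int\phi\,v\,d\xi=0,\qquad\|v(s)\|_{L^4(B_4)}\le c\,m(s).
\end{equation}

\step3 Let $\pi$ be as in Lemma \ref{bounded}, so that $\|\pi\|_2\le c\,m^2$.
The difference $p_h=\bar p-\pi$ is harmonic in $B_4$. By the mean value
property, on $B_2$,
\[
|\nabla^2p_h|=|\phi*\nabla^2\bar p-\nabla^2\phi*\pi|\le c\,(P+m^2),
\]
because $Z+\xi$ is within distance $3$ of $X$. In $Q_2$ the field $v$ has
pressure $\pi$ and force $b=\bar f-\ddot Z-\nabla p_h$, and
$|\nabla b|\le c(P+m^2+\eps^2)$ there. Testing the momentum equation with
$\phi$, and using (\ref{vsmall}) to remove the time derivative, gives
\[
\Big|\int\phi\,b\,d\xi\Big|=
\Big|\int\left(v\,\Delta\phi+v\,(v\cdot\nabla\phi)+\pi\nabla\phi\right)d\xi\Big|
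\le c\,(m+m^2).
\]
By (\ref{small}), therefore, $\|b\|_{L^1(-4,0;L^\infty(B_2))}\le c\,\eps$.

\step4 Lemma \ref{bounded} now gives $|v|\le c\,\eps$ on $Q_{1/2}$. If $\eps$
is small enough, Lemma \ref{analytic} applies with $g=\bar f-\bar f(0,s)$.
Since $t$ is a regular time, its conclusion extends by continuity to
$(\xi,s)=(0,0)$. In the original variables it gives $\kappa(X(t),t)\le8A/r$,
which is (\ref{key}).

Because $X(t,\cdot)$ preserves measure, (\ref{key}) and (\ref{ricint}) give
(\ref{mainineq}). Take $t_1=1$ and $t_2=T\to\infty$ and use (\ref{DF}) to
obtain the upper bounds in (\ref{twosided}). The lower bound follows from
$|\nabla u|^2\le3\kappa^4$. \qed

\subsection{The size of the bad set and the cost of resolving it}

\begin{corollary}\label{cor}
For every suitable weak solution the following hold.
\begin{enumerate}
\item For $\Lambda>0$, the mean fraction of $V$ on which
$\kappa>\Lambda/\eta_K$ is at most $c\Lambda^{-4}$. For $0<\mu<1$, the mean
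fraction on which $\kappa>\Rey^{3/(4\mu)}$ is at most
$c\,\Rey^{-3(1/\mu-1)}$.

\item $\av{\sup_x\kappa}\le c\,\Rey^3$, and for every $n\ge1$
\[
\av{\int_V\big(|\nabla^nu|/n!\big)^{4/(n+1)}dx}\le c\,\Rey^3
\]
with $c$ independent of $n$.

\item The classical derivatives $\nabla^nu$, $n\geq1$, belong to
$L^\beta_{loc}((0,\infty);L^q(V))$ whenever
\[
\frac1\beta+\frac3q=n+1,\quad0<\beta\le q\le\infty,\qquad\text{or}\qquad
\frac1\beta+\frac1q=\frac{n+1}2,\quad0<q\le\beta\le\infty .
\]

\item At each regular time $V$ can be divided into $\mathcal N(t)$ cubes, with
$\av{\mathcal N}\le c\,\Rey^{9/4}$, in such a way that on a cube of side $\rho$
the central Taylor polynomial of any degree $d$ differs from $u$ by at most
$4^{-d}/\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part 1 is Markov's inequality. The second bound in part 2 follows from
$|\nabla^nu|\le3^{n/2}n!\,\kappa^{n+1}$.

Write $|z|_1=\sum|z_i|$. At a regular time, if $\kappa(x)|z|_1<1$ and
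$|\alpha|=n\ge1$, Taylor's series gives
\[
|\partial^\alpha u(x+z)|\le\sum_{k\ge0}\frac{(n+k)!}{k!}\kappa(x)^{n+k+1}|z|_1^k
=n!\left(\frac{\kappa(x)}{1-\kappa(x)|z|_1}\right)^{n+1}.
\]
Thus $1/\kappa$ is $1$-Lipschitz for the norm $|\cdot|_1$, unless $u\equiv0$.
Let $D=\int_V\kappa^4dx$. Integration over a ball of radius comparable to
$1/\sup\kappa$ about a maximum point shows that $\sup\kappa\le1+cD$, which
completes part 2. It also gives $\int_V\kappa^sdx\le(1+cD)^{s-3}$ for $s\ge4$.
With $s=(n+1)q$ this is the first case of part 3. The second case is
H\"older's inequality between the two terms of (\ref{mainineq}).

For part 4, take the maximal dyadic sub-cubes of $V$ on which
$6\rho\kappa\le1$. From the centre of such a cube $\kappa|z|_1\le1/4$, which
gives the error bound. If the cube is not $V$, its parent contains a point
where $1/\kappa<12\rho$, and so $1/\kappa<18\rho$ throughout the cube. Hence
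$\mathcal N\le1+18^3\int_V\kappa^3dx$. H\"older's inequality and
(\ref{twosided}) finish the proof.
\end{proof}

\section{What remains without an energy inequality?}\label{nolei}

Suitability entered the local argument through Lemma \ref{bounded}. It can be
avoided for all $n$ with $4/(n+1)\ge1$. Let $S_j$ have the symbol
$\chi(2^{-j}k)$, where $\chi$ is smooth and radial, $\chi=1$ for $|k|\le1$ and
$\chi=0$ for $|k|\ge2$. Put $\Delta_j=S_j-S_{j-1}$ and, in this section,
$u_j=\Delta_ju$. Then $u=\sum_{j\ge0}u_j$.

\begin{theorem}\label{weak}
Every weak solution belongs to $L^1_{loc}((0,\infty);B^3_{1,1})$, and its
distributional derivatives satisfy
\[
\int_{t_1}^{t_2}\Big(\sum_{j\ge0}8^j\|u_j\|_1+\|\nabla^3u\|_1
+\|\nabla^2u\|_{4/3}^{4/3}\Big)dt\le c\,\cR .
\]
\end{theorem}

\begin{proof}
\textbf{Step 1:} Along a path put $U(\cdot,s)=u(\cdot,s)-\dot X(s)$ and
\[
G=f-\nabla p-\dv(U\otimes U)=f-\mathbb P\dv(U\otimes U),
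\]
where $\mathbb P$ is the Leray projector. Let $T$ be convolution with a
Schwartz function. The field $Te^{(t-s)\Delta}u(s)$ is smooth in $x$, with
spatial derivatives that are Lipschitz in $s$. Differentiating it along the
path gives, for $t'<t$,
\begin{equation}\label{duh}
Tu(X(t),t)=\big[Te^{(t-t')\Delta}u(t')\big](X(t'))
+\int_{t'}^t\big[Te^{(t-s)\Delta}G(s)\big](X(s))\,ds .
\end{equation}
First take $T=\nabla\phi_r*$ with $\phi\in\cF$. The kernel of
$Te^{\sigma\Delta}$ is $\nabla\tilde\phi_\rho$, where
$\rho=\max(r,\sqrt\sigma)$ and $\tilde\phi\in c\cF$. In particular
$|\nabla^2\tilde\phi|\le c(1+|z|)^{-10}$. By (\ref{poinc}), the term
$U\otimes U$ contributes at most $c\,m^2$ to the integrand. The pressure
contributes at most $cP$ and the force at most $c\,\Gr$. The first term on the
right of (\ref{duh}) is at most $c\,m(X(t'),t')$, and by (\ref{window}) there
is a $t'\in J(t)$ at which $m^2\le6y(t)^2$. Using (\ref{window}) again for the
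integral, we obtain
\begin{equation}\label{grand}
(\nabla u)^*(X(t),t)\le c\,y(t)\qquad(t>0).
\end{equation}

\step2 The kernel of $\Delta_j$ is a divergence, so
$|u_j|\le c\,2^{-j}(\nabla u)^*$. Split $U=U^<+U^>$, where
$U^<=S_{j-4}u-\dot X$ and $U^>=u-S_{j-4}u$. Sum the bound on $u_i(X(s))$ over
$i\ge j-3$, and apply the mean value theorem to $S_{j-4}u$. With (\ref{grand})
this gives, for almost every $s$,
\[
|U^<(X(s)+z,s)|\le c\,2^{-j}y(s)\,(1+2^j|z|)^{11}.
\]
The operator $\Delta_j$ annihilates $U^<\otimes U^<$, and also $f$ if $j\ge1$.
In the cross terms $U^>$ may be replaced by $\tilde u_j=\sum_{|i-j|\le3}u_i$.
The kernel of $\Delta_je^{\sigma\Delta}\mathbb P\dv$ is bounded by
$c\,2^{4j}e^{-4^j\sigma/8}(1+2^j|z|)^{-15}$. With
$\Phi_j=2^{3j}(1+2^j|z|)^{-4}$ it follows that, at the point $X(s)$ and for
$j\ge1$,
\begin{equation}\label{para}
|\Delta_je^{\sigma\Delta}G|\le c\,e^{-4^j\sigma/8}\,
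\Phi_j*\left(y(s)|\tilde u_j|+2^j|u-S_{j-4}u|^2\right).
\end{equation}

Let $\Lambda>1$ be a large constant. If $4^j<\Lambda y(t)$, which includes
$j=0$, use the bound $8^j|u_j(X(t),t)|\le c\,4^jy(t)$. Otherwise apply
(\ref{duh}) on $J(t)$ with $T=\Delta_j$, noting that
$y(s)\le2y(t)\le2\cdot4^j/\Lambda$ there. The initial term is estimated by
(\ref{grand}) and the integral by (\ref{para}). In both cases, with $y=y(t)$,
\begin{align}
8^j|u_j(X(t),t)|\le{}&c\,4^jy\left(\one_{4^j<\Lambda y}+e^{-4^j/(16y)}\right)
\label{pointj}\\
&+c\int_{t/2}^t4^je^{-4^j(t-s)/8}\,\Phi_j*
\left(\Lambda^{-1}8^j|\tilde u_j|+4^j|u-S_{j-4}u|^2\right)(X(s),s)\,ds .\notag
\end{align}

\step3 Let $I_j=8^j\int_0^{t_2}\vartheta\|u_j\|_1dt$. Multiply (\ref{pointj})
by $\vartheta(t)$ and integrate in $a$ and $t$, using
$\vartheta(t)\le4\vartheta(s)$ for $s\ge t/2$. The first terms on the right sum
over $j$ to at most $c\Lambda y^2$, and
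$\sum_j4^j\|u-S_{j-4}u\|_2^2\le cH_1$. By (\ref{ricint}), therefore,
\[
I_j\le\alpha_j+c\,\Lambda^{-1}\sum_{|i-j|\le3}I_i,\qquad
\sum_j\alpha_j\le c\,\Lambda\cR .
\]
Since $I_j=O(8^j)$, the sum $\sum_j\min(1,16^{N-j})I_j$ is finite for each $N$.
The weights change by a factor at most $16^3$ when $|i-j|\le3$, so an absolute
choice of $\Lambda$ absorbs the last term. Letting $N\to\infty$ gives
$\sum_jI_j\le c\,\cR$.

Bernstein's inequality gives $\|\nabla^3u\|_1\le c\sum_j8^j\|u_j\|_1$. Finally,
the Gagliardo-Nirenberg inequality
$\|\nabla^2u\|_{4/3}^2\le c\|\nabla u\|_2\|\nabla^3u\|_1$ implies
$\|\nabla^2u\|_{4/3}^{4/3}\le c(H_1+\|\nabla^3u\|_1)$.
\end{proof}

\section{How long can a bad interval last?}\label{bad}

In \cite{GD} a large lower bound on the dissipation is found on those parts of
a bad interval where $F_n$ increases. The smoothing estimate (\ref{local})
provides such a bound on all but a short final segment. The interval must then
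end before its energy is exhausted.

\begin{theorem}\label{width}
For each $n\ge1$ there is a constant $C_n$ with the following property. Let $u$
be a Leray solution with $\kappa_n>K$ almost everywhere on an interval $I$, and
let $E$ be the essential limit of $F_0$ at the left end of $I$, taken from
within $I$. Then
\begin{align*}
|I|&\le C_1K^{-2}\ln E
&&\text{if }n=1\text{ and }K^2\ge C_1\Gr^{1/2+\delta},\\
|I|&\le C_n\left(E^{2n-2}K^{-2n}\right)^{1/(2n-1)}
&&\text{if }n\ge2\text{ and }K^{2n}\ge C_n\Gr^{2n-1}E^{n-3/2}.
\end{align*}
\end{theorem}

\begin{proof}
\textbf{Step 1:} With $c_n$ as in (\ref{local}), define $h(s)$ by
$8c_nh^{2n-1}=K^{2n}F_0(s)$. Recall that $F_0\ge|V|\Gr^{1-2\delta}\geq|V|$. If
$C_n$ is large, the hypotheses imply $K^{2n}\ge2$ and
\begin{equation}\label{hbig}
h(s)\ge2\|f\|_2F_0(s)^{1/2}\ge\Gr\qquad\text{whenever }F_0(s)\le2E .
\end{equation}
At such times $c_0h^{-2}\le c_0h^{-1}\le\sigma$, where
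$\sigma=c_n'K^{-2n/(2n-1)}$. Let $I'$ be $I$ with a final segment of length
$2\sigma$ removed.

Let $s\in I'$ be regular, with $F_0(s)\le2E$, and suppose that
$H_1(s)\le h=h(s)$. On the interval $[s,s']$ of (\ref{local}) the energy
equality gives $\dot F_0\ge-c\,hF_0$. Since $c_0$ is small and $h\ge1$, it
follows that $F_0(s')\ge\frac12F_0(s)$. Hence
\[
\kappa_n(s')^{2n}\le1+\frac{2c_nh^{2n-1}}{F_0(s)}\le\tfrac34K^{2n}.
\]
This is impossible, because $s'$ is a regular time inside $I$. Thus
$H_1(s)>h(s)$.

\step2 By (\ref{EI}), $F_0$ agrees almost everywhere with a function of locally
bounded variation that has no upward jumps. As long as $F_0\le2E$, Step 1 and
(\ref{hbig}) give, on $I'$,
\[
\dot F_0\le-2H_1+2\|f\|_2F_0^{1/2}\le-h
=-\left(K^{2n}F_0/8c_n\right)^{1/(2n-1)}.
\]
So $F_0$ decreases from $E$, and the inequality holds throughout $I'$.
Integrating it, with $F_0\ge1$, gives the stated bounds for $|I'|$. The length
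$2\sigma$ satisfies the same bounds.
\end{proof}

\begin{corollary}\label{widthcor}
Let $\Rey$ be large in terms of $n$ and $\mu$. After the initial transient, the
width $(\Delta t)_b$ of a bad interval (\ref{GDbad}) of a Leray solution
satisfies the following.
\begin{enumerate}
\item If $n=1$ and $0<\mu<1$, then
$(\Delta t)_b\le c_\mu\Rey^{-2\lambda_1/\mu}\ln\Rey$.
\item If $n\ge2$ and $0<\mu<n\lambda_n/(4n-4)$, which includes every
$\mu\le3/4$, then $(\Delta t)_b\le c_{n,\mu}\Rey^{-a_n^*}$.
\item If $n\ge2$, $0<\mu<1$, and the interval begins with $E\le c\,\Rey^2$, the
order of the mean energy, then
\[
(\Delta t)_b\le c_{n,\mu}\Rey^{-1-\frac{2n}{2n-1}\lambda_n(1/\mu-1)}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{width} with $K=c_{n,\mu}\Rey^{\lambda_n/\mu}$,
$\Gr\le c\,\Rey^2$ and $E\le c\,\Rey^4$, or $E\le c\,\Rey^2$ in part 3. For
large $\Rey$ its hypothesis holds provided $2n\lambda_n/\mu$ exceeds
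$1+2\delta$, $8n-8$ and $6n-5$ in the three cases respectively. Since
$2n\lambda_n=6n-5+2\delta$, the stated ranges of $\mu$ suffice.
\end{proof}

\section{Discussion}\label{disc}

The Kolmogorov length is defined from the first derivatives of the velocity.
Theorem \ref{main} shows that, on most of space-time, it governs all the others
as well. Structure that is finer by a factor $\Lambda$ is confined to a fraction
$c\Lambda^{-4}$. The exponent $3$ found in \cite{DG,GD,G19} reappears in
Corollary \ref{cor} as the bound for the single worst point: one spot of radius
$1/\kappa$ contributes about $\kappa$ to $\int_V\kappa^4dx$, so it could take up
the whole allowance $\Rey^3$.

Four questions are not settled by these results.
\begin{enumerate}
\item Singularities in the bad set are not excluded. The recent blow-up
construction of OpenAI, of which an account is given in \cite{LR}, uses a
time-dependent force and does not cover the steady narrow-band force considered
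here.

\item The exponents $\lambda_n$ for the $L^2$-based moments $\kappa_n$ have not
been lowered. Nor is it shown that $\Rey^3$ is attained in (\ref{twosided}). By
the two-sided bound, that question is equivalent to the saturation of the
Doering-Foias estimate for the dissipation.

\item For derivatives of order four and above, the proof needs the local energy
inequality.

\item For $n\ge2$ and $n\lambda_n/(4n-4)\le\mu<1$, the estimate for the width of
a bad interval requires a bound on its initial energy.
\end{enumerate}

\end{document}
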